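# Classical Activation on Long Intervals and the Tunnel Splitting of the Quantum Double Well

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sharp weak-noise rate formulas for the stochastic Ginzburg–Landau equation have been proved for intervals of bounded length. We determine the relaxation rate, including its prefactor, when the length $L$ diverges as the noise strength $T$ vanishes. A single formula holds for all $L\gg\ln(1/T)$, including $L=\infty$. It expresses the classical rate through the tunnel splitting of a quantum particle in the same potential. As $L$ passes through the correlation length, the activation energy reaches twice the kink energy. On the infinite line the rate is asymptotic to $(48/\pi)\exp(-4\sqrt2/3T)$.

## I. Introduction

A bistable field driven by weak noise reverses at a rate that depends on the length $L$ of its domain. Maier and Stein found a critical length at which the saddle configuration bifurcates and the Kramers prefactor diverges [1]. Stein related this transition to the crossover from activation to quantum tunneling [2].

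The theory on a bounded interval has since been made rigorous. Berglund and Gentz obtained the mean reversal time at every fixed length, including the critical one [3], and Barret independently treated noncritical lengths [4]. Brooks and Di Gesù recently proved the corresponding law for the spectral gap [5]. They keep $L$ fixed and leave aside the joint limit $T\to0$, $L\to\infty$.

In that limit a Gaussian expansion about one saddle no longer applies. The domain wall, or kink, diffuses, and a long enough system contains many kinks. The equilibrium measure in this regime is understood [6,7], as is the motion of one kink over polynomial times [8]. Rates have been studied through models of diffusing and annihilating particles, which lead to a nucleation rate proportional to the squared kink density [9]. Rolland, Bouchet and Simonnet predicted from such a model, and observed numerically, a prefactor that is algebraic in $L$ [10].

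Here we prove a sharp formula for the spectral gap in the joint limit. Its form is the one suggested by the particle picture and by Glauber's solution of the kinetic Ising chain [11]. What is new is its derivation from the field equation, with exact constants and no upper restriction on $L$.

## II. Model

Consider a field on $[0,L]$ with Neumann boundary conditions, obeying

$$\partial_t\phi=\partial_{zz}\phi-V'(\phi)+\sqrt{2T}\,\xi,\qquad V(\phi)=\tfrac14(1-\phi^2)^2, \tag{1}$$

where $\xi$ is space-time white noise. The kink $u(z)=\tanh(z/\sqrt2)$ has energy $E=\int u'^2=2\sqrt2/3$. The dynamics is reversible with respect to the Gibbs measure $\mu\propto e^{-\mathcal H/T}$, where $\mathcal H=\int[\frac12\phi'^2+V(\phi)]$.

Write $\langle\cdot\rangle$ for averages under $\mu$, and put $\nabla F=\delta F/\delta\phi(z)$ and $|\nabla F|_W^2=\int_W(\nabla F)^2dz$. The relaxation rate is the spectral gap

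$$\gamma(L,T)=\inf_F\frac{T\,\mathcal D(F)}{\operatorname{Var}F},\qquad \mathcal D(F)=\big\langle|\nabla F|^2_{[0,L]}\big\rangle. \tag{2}$$

For $L=\infty$ we use the Gibbs measure on $\mathbb R$ and local observables $F$.

Let $e_0<e_1<\cdots$ be the eigenvalues of $h=-\frac T2\partial_x^2+V(x)/T$. The operator $Th$ describes a quantum particle with $\hbar=T$. Its tunnel splitting $T\Delta$ is known [12]:

$$\Delta=e_1-e_0=(1+o(1))\sqrt{\frac{48E}{\pi T}}\;e^{-E/T}. \tag{3}$$

**Theorem.** *Let $k\in(0,\pi/L)$ solve $k\tan(kL/2)=\Delta$, with $k=0$ if $L=\infty$. If $T\to0$ and $L/\ln(1/T)\to\infty$ in any manner, then*

$$\gamma(L,T)=(1+o(1))\,\frac TE\,(\Delta^2+k^2). \tag{4}$$

*In particular,*

$$\gamma\sim\frac8L\sqrt{\frac{3T}{\pi E}}\,e^{-E/T}\quad(L\Delta\to0),\qquad\quad\gamma\sim\frac{48}{\pi}\,e^{-2E/T}\quad(L\Delta\to\infty). \tag{5}$$

The upper bound is proved in Sec. IV. For the lower bound we pass to subsequences and treat $T\ln L\to0$ in Sec. VI and $L\ge e^{c/T}$ in Sec. VII.

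It suffices to prove the lower bound for bounded increasing $F$ with bounded gradient. The semigroup of (1) preserves this class, by the comparison principle and $V''\ge-1$ [13]. A Poincaré inequality on the class therefore gives exponential decay of the variance of each member. Since the class spans a dense subspace of $L^2(\mu)$, the spectral theorem gives the gap.

We call a subinterval $W$ a *window*. The symbols $\langle\cdot\rangle_W$ and $\operatorname{Var}_W$ denote conditioning on the field outside $W$. Each end of a window is thus either fixed or a wall ($0$ or $L$). Positive constants $c,C$ do not depend on $T$ or $L$, and $T$ is always small.

Three standard tools will be used.

* **Convexity** [14]. Suppose the Hessian of the energy is at least $\mathcal C>0$ on a convex set. The Gibbs measure restricted to that set satisfies $\operatorname{Var}F\le T\langle(\nabla F,\mathcal C^{-1}\nabla F)\rangle$. Absolute central moments of linear functionals are at most those of the Gaussian with covariance $T\mathcal C^{-1}$.
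* **Monotonicity.** The law of the field given its values at finitely many points increases stochastically with those values.
* **Doeblin's bound.** Suppose that resampling windows $W_1,\dots,W_r$ in turn gives a kernel $Q$ with $Q(\phi,\cdot)\ge\theta\nu$ for a fixed probability measure $\nu$. Then

$$\operatorname{Var}F\le4r\theta^{-2}\sum_i\langle\operatorname{Var}_{W_i}F\rangle. \tag{6}$$

Indeed, for centered $F$ one has $\|QF\|^2\le(1-\theta)\|F\|^2$ and $\|F-QF\|\le\sum_i\|F-\langle F\rangle_{W_i}\|$.

## III. The Quantum Double Well

The operator $h$ is the transfer operator of the field [15]. Let $\psi_0,\psi_1$ be its lowest normalized eigenfunctions and $K_t$ the kernel of $e^{-th}$. Put

$$\varrho(dx)=\psi_0^2\,dx,\qquad s=\frac{\psi_1}{\psi_0},\qquad P_t(a,b)=\frac{e^{e_0t}K_t(a,b)}{\psi_0(a)\psi_0(b)}.$$

The function $s$ is odd and monotone, and we take it increasing. The Gibbs measure $\mathbb P$ on $\mathbb R$, with expectation $\mathbb E$, is the stationary Markov process in $z$ with transition law $P_t(a,b)\varrho(db)$. On $[0,L]$,

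$$d\mu\propto g_0(\phi(0))\,g_0(\phi(L))\,d\mathbb P,\qquad g_0=\frac1{\psi_0\int\psi_0}. \tag{7}$$

We use the following semiclassical facts [16]. One has $e_0\to1/\sqrt2$ and $e_2-e_0\to\sqrt2$. In $L^2$, $\psi_0$ and $\psi_1$ approach the even and odd combinations of the harmonic ground states at $\pm1$. Locally uniformly,

$$T\ln\psi_0\to-d,\qquad d(x)=\Big|\int_1^{|x|}\sqrt{2V}\Big|,$$

and $\psi_0\le e^{-c|x|/T}$ for large $|x|$.

By Schilder's theorem, $-T\ln K_t(a,b)$ converges locally uniformly to the least energy of a path of length $t$ from $a$ to $b$. On a fixed interval $[z,z']$, $\mathbb P$ obeys a large deviation principle in the supremum norm, with good rate function

$$\mathcal H_{[z,z']}(\phi)+d(\phi(z))+d(\phi(z')). \tag{8}$$

### A. Short windows

**Lemma 1.** *If $|W|\le1$, then $\operatorname{Var}_WF\le T\langle|\nabla F|_W^2\rangle_W$. Moreover, $\phi(z)=\phi_{\rm cl}(z)+O(\sqrt T)$ in mean square, uniformly in the end values. Here $\phi_{\rm cl}$ is the unique solution of $\phi''=V'(\phi)$ with the same boundary conditions.*

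*Proof.* The Hessian is at least $-\partial_z^2-1\ge1$. Convexity gives the first claim and shows that the central moments of $\phi(z)$ of order $p$ are $O(T^{p/2})$. The mean $\bar\phi$ therefore satisfies
$$\bar\phi''=\langle V'(\phi)\rangle_W=V'(\bar\phi)+O(T(1+|\bar\phi|)).$$
Thus $y=\bar\phi-\phi_{\rm cl}$ solves $-y''+(Q-1)y=O(T(1+|\bar\phi|))$ with $Q\ge\frac34\bar\phi^2$. Apply the maximum principle with the barrier $CT\cos(1.2z)$, measuring $z$ from an end (the wall, if there is one). This gives $|y|\le CT$. ∎

The maximum principle also shows that $\phi_{\rm cl}$ is increasing and Lipschitz in the end values. It gives the Keller–Osserman bound $|\phi_{\rm cl}|\le C/r$ at distance $r$ from the fixed ends, whatever their values.

### B. The transition kernel

Set $B(a,b)=2\int_0^{\min(|a|,|b|,1)}\sqrt{2V}$ if $ab<0$, and $B(a,b)=0$ otherwise. Thus $0\le B\le E$.

**Lemma 2.** *For each $\varepsilon>0$ there are $t_\varepsilon\ge2$ and $\eta>0$ such that*

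$$|T\ln P_t+B|\le\varepsilon\ \text{ on }\mathbb R^2, \tag{9}$$

*uniformly for $t$ in bounded subsets of $[t_\varepsilon,\infty)$, and*

$$P_t(a,b)\le t\,e^{[C\varepsilon-B(a,1)]/T}\qquad(t\ge t_\varepsilon,\ a\in\mathbb R,\ b\ge1-\eta). \tag{10}$$

*Furthermore, for $t\ge C\ln(1/T)$ and all $a,b$,*

$$\big|P_t(a,b)-1-e^{-\Delta t}s(a)s(b)\big|\le T^{-C}e^{-t}. \tag{11}$$

*Proof.* A long path of bounded energy passes close to a well. As $t\to\infty$, the least energy therefore tends to $\min_{w=\pm1}\big(|\int_a^w\sqrt{2V}|+|\int_w^b\sqrt{2V}|\big)$. This gives (9) for bounded $a,b$.

By Lemma 1 there is $b_0>1$ such that every bridge of length at least one has $|\phi(\frac12)|\le b_0$ with probability at least $\frac12$. For $a>b_0$, apply the strong Markov property at the first visit to $b_0$. It shows that $P_t(a,b)$ is within a factor two of an average of $P_{t'}(b_0,b)$ over $t'\in[t-\frac12,t]$. Symmetry and the same argument for $b$ complete (9).

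Since $\sup P_t$ decreases with $t$ and $\inf P_t$ increases,

$$e^{-(E+\varepsilon)/T}\le P_t\le e^{\varepsilon/T}\qquad(t\ge t_\varepsilon). \tag{12}$$

For (10), take $\eta$ so small that $|B(\cdot,b)-B(\cdot,1)|\le\varepsilon$. We may assume $t\ge2t_\varepsilon$. One always has $B(a,x)\ge\min\{B(a,1),B(-1,x)\}$, so (9) and the semigroup property give
$$P_t(a,b)\le e^{2\varepsilon/T}\big[P_{t_\varepsilon}(a,1)+P_t(-1,b)\big].$$
They also give $P_t(-1,b)\le e^{C\varepsilon/T}P_t(a',b')$ for all $a'\le-1$ and $b'\ge1$. Integrate this against $(s(a')-s(b'))^2\varrho(da')\varrho(db')$, and use $\mathbb E[s(\phi(0))-s(\phi(t))]^2\le2\Delta t$. The result is $P_t(-1,b)\le Ce^{C\varepsilon/T}\Delta t$, which proves (10).

For (11) we use the method of Rosen and of Davies and Simon [17]. For $a\ge0$, restrict the integral $\psi_0(a)=e^{e_0}\int K_1(a,x)\psi_0(x)dx$ to $|x-1|\le\sqrt T$. Jensen's inequality for the Brownian bridge gives $\psi_0\ge c\,e^{-CV/T}$. If $f=v\psi_0$ has unit norm, then $\|f\|_\infty^2\le\|f'\|_2$, and hence
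$$\int v^2\ln v^2\,d\varrho\le\ln\|f'\|_2+\frac CT\int Vf^2+C\le C(f,(h-e_0)f)+C\ln(1/T).$$
Gross's theorem now bounds the norm of $P_t:L^2(\varrho)\to L^{1/T}(\varrho)$ by $T^{-C}$ at $t=C\ln(1/T)$. By (12), $P_{t_\varepsilon}$ maps $L^{1/T}$ to $L^\infty$ with norm at most $e^\varepsilon$. Use the resulting $L^2\to L^\infty$ bound at both ends of the interval, and $e_2-e_0>1$ in between. This gives (11). ∎

We record some consequences. Fix $t_*=C\ln(1/T)$ so large that the error in (11) is $o(1)$ at $t_*/2$. Since $g_0$ is positive and even with $\varrho(g_0)=1$,

$$|P_tg_0-1|\le T^{-C}e^{-t}\qquad(t\ge t_*/2). \tag{13}$$

Integrating $h\psi_0=e_0\psi_0$ gives $\int V\psi_0=Te_0\int\psi_0$. Hence half of $\int\psi_0$ comes from within $O(\sqrt T)$ of the wells, and $\int\psi_0$ is of order $T^{1/4}$. Also $\|\psi_0\|_\infty\le CT^{-1/4}$. It follows that

$$g_0\ge c,\qquad\varrho\big(\min(g_0,1/T)\big)\to1. \tag{14}$$

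Finally put $R=T^{-2}$ and $S=\sup|s|$. Then

$$1\le S^2\le e^{\Delta R},\qquad\varrho(|s|)\ge1/S,\qquad|s(x)|=1+O(e^{-c/T})\ \ (|x|\ge\tfrac12). \tag{15}$$

The upper bound on $S$ follows by comparing (11) with (12) at $t=R$. The two lower bounds follow from $\varrho(s^2)=1$. The last statement follows from $(S^2-s(\frac12)^2)\,\varrho([-\frac12,\frac12])\le S^2-1$ and $2d(\frac12)<E$.

## IV. The Kink

### A. Shape and density

**Lemma 3.** *For $\delta>0$ there are $c>0$ and $\delta'\in(0,\delta^2]$ with the following property. For an interval $J$ with $|J|\ge1$, let $\mathcal X_J$ be the event that $|\phi(x_0)|\le\delta'$ at some $x_0\in J$, but $\phi$ is not within $\delta^2$ on $J$ of any of the profiles $\pm u(\cdot-x_0)$, $\pm|u(\cdot-x_0)|$. Then*

$$\mathbb P(\mathcal X_J)\le|J|^2e^{-(E+c)/T},\qquad\mathbb P(\phi\text{ has a zero in }J)\le|J|\,e^{-(E-o(1))/T}.$$

*Proof.* Since $\frac12\phi'^2+V\ge\sqrt{2V}|\phi'|$, each side of a zero contributes at least $d(0)=E/2$ to (8). Equality holds only for the four profiles. This proves the second bound.

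It also shows that a deviation of $\delta^2$ within any fixed distance of a zero has rate strictly above $E$. By compactness, the same holds for points with $|\phi(x_0)|\le\delta'$ when $\delta'$ is small.

A deviation $||\phi|-1|\ge\delta^2/2$ in a distant unit interval has rate $c_1>0$. By (12) with $\varepsilon=c_1/3$, its joint probability with $|\phi|\le\delta'$ somewhere in a given unit interval is at most $e^{-(E+c_1/3)/T}$. Summing over pairs of unit intervals proves the first bound. ∎

From now on $\delta$ is small and fixed, and it is sent to zero last. Constants in exponents may depend on $\delta$, but those in $O(\delta)$ do not.

Cut off $u$ to obtain a smooth, odd, nondecreasing $\zeta$ that equals $\pm1$ for $\pm z\ge A$. Take $A$ so large that $\zeta-u$ and its first three derivatives are at most $\delta^2$ in $L^1\cap L^\infty$. Put $\zeta_x=\zeta(\cdot-x)$ and $m_x=(\phi,\zeta_x')$. For $[x-A,x+A]\subset J$, define the weight

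$$\kappa_x(\phi)=\mathbf 1\{|\phi-\zeta_x|\le\delta\text{ on }J\}\ \frac{e^{-m_x^2/2T}}{\sqrt{2\pi T}}\ \partial_xm_x. \tag{16}$$

It marks a kink at $x$. Let $\kappa_x^\circ$ be the same weight with $J=[x-A,x+A]$.

The points where $\kappa_x\neq0$ lie within $O(\delta)$ of one another, and $\partial_xm_x=E+O(\delta)$ between them. If $\phi$ is within $\delta^2$ of $u(\cdot-x_0)$, the indicator equals one for $|x-x_0|\le\delta$, while $|m_x|\ge c\delta$ for $|x-x_0|\ge\delta$. Consequently:

**(a)** Always $\int\kappa_x\,dx\le1$. The integral is at least $1-e^{-c/T}$ if $\phi$ is within $\delta^2$ of $u(\cdot-x_0)$ on $J$, with $x_0$ at least $2A$ from the ends.

**(b)** Outside $\mathcal X_J$, one has $0\le\kappa_x^\circ-\kappa_x\le e^{-c/T}\mathbf 1\{\phi\text{ has a zero in }J\}$.

Take $J=[0,M]$ with $M=e^{\beta/T}$ and $\beta$ small. By (11) and (15),
$$\mathbb P(\phi(0)<0<\phi(M))=(1+o(1))\Delta M/4.$$
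By (a), (b) and Lemma 3, this differs from $\int_A^{M-A}\mathbb E\kappa_x^\circ\,dx$ by $o(\Delta M)$. Stationarity gives

$$\mathbb E\kappa_x^\circ=(1+o(1))\,\Delta/4. \tag{17}$$

### B. The cost of a displacement

**Lemma 4.** *For a window $J$, let $q(x)=\langle\kappa_x\rangle_J$, $\nu_x(\cdot)=\langle\kappa_x\,\cdot\rangle_J/q(x)$ and $f(x)=\nu_x(F)$. Where $q>0$,*

$$f'(x)^2\le\nu_x\Big(E\,|\nabla F|^2_{[x-A,x+A]}+O(\delta)\,|\nabla F|_J^2\Big). \tag{18}$$

*Proof.* In the variable $y=\phi-\zeta_x$, the measure $\nu_x$ lives on the convex set $|y|\le\delta$. Neither this set nor the end values of $y$ depend on $x$. The energy is
$$U_x(y)=\mathcal H(\zeta_x+y)+\tfrac12(y,\zeta_x')^2-T\ln\big[\|\zeta'\|^2-(y,\zeta_x'')\big].$$

On $\mathbb R$, the operator $-\partial_z^2+V''(u)$ has the zero mode $u'$ and is at least $3/2$ on its orthogonal complement. The second term of $U_x$ lifts the zero mode, and the third is convex. Far from $x$, $V''$ is close to 2. A partition of unity on the scale $A$ therefore bounds the Hessian below by an absolute positive constant, for fixed or free ends.

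The gradient of $\partial_xU_x$ is $\zeta_x'''-V''(\zeta_x+y)\zeta_x'+O(\delta)$ in $L^2$. This is $O(\delta)$, because $u'''=V''(u)u'$. Now
$$f'(x)=-\nu_x\big((\nabla F,\zeta_x')\big)-T^{-1}\operatorname{Cov}_{\nu_x}(F,\partial_xU_x).$$
By convexity the second term is $O(\delta)\,\nu_x(|\nabla F|_J^2)^{1/2}$. Apply the Cauchy–Schwarz inequality to the first, with $\|\zeta'\|^2=E+O(\delta)$. ∎

### C. Upper bound on the rate

Let $\Theta$ be odd, equal to $\pm1$ for $\pm m\ge\delta'$, with $\Theta'(m)\propto e^{-m^2/2T}$ in between. Put $w(x)=\cos k(x-L/2)$ and use the trial function
$$G=\int_{t_*}^{L-t_*}w(x)\,\Theta(m_x)\,dx.$$
It has mean zero. By (13), we may compute with $\mathbb P$ in place of $\mu$, at the cost of a factor $1+o(1)$.

By (11) and (15), for $|x-y|\ge t_*$,
$$\mathbb E\,\Theta(m_x)\Theta(m_y)=(1+o(1))e^{-\Delta|x-y|}+O(e^{t_*-|x-y|}).$$
The equation for $k$ says that $w$ is the principal eigenfunction of the kernel $e^{-\Delta|x-y|}$ on $[0,L]$. The eigenvalue is $2\Delta/(\Delta^2+k^2)\ge c\min(L,1/\Delta)\gg t_*$. The strip $|x-y|<t_*$ and the truncation at the walls are therefore negligible, and

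$$\operatorname{Var}G=(1+o(1))\frac{2\Delta}{\Delta^2+k^2}\int w^2. \tag{19}$$

The Cauchy–Schwarz inequality and stationarity give
$$\mathcal D(G)\le(1+o(1))\,\|\zeta'\|^2\ \mathbb E\Big[\Theta'(m_0)\int_{-2A}^{2A}\Theta'(m_y)\,dy\Big]\int w^2.$$
Take $J=[-3A,3A]$. The event $\mathcal X_J$ contributes $o(\Delta)$ to the expectation.

Outside $\mathcal X_J$, the condition $|m_y|\le\delta'$ forces $|\phi|\le\delta'$ somewhere in $J$, so $\phi$ is close to one of the four profiles. The profiles $\pm|u|$ have $|m_y|\ge c$. Hence $\phi$ is a kink or antikink centered within $O(\delta^2)$ of $y$, and
$$\Theta'(m_y)\le(2/E+O(\delta))\,[\kappa_y(\phi)+\kappa_y(-\phi)].$$
By (a) and (17), the expectation is at most $(2/E^2+O(\delta))\Delta$. Thus $\mathcal D(G)\le(2/E+O(\delta))\Delta\int w^2$.

Together with (19), this proves the upper bound in (4). Since the computation used $\mathbb P$, taking $L\gg1/\Delta$ proves it on the infinite line too.

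## V. Local Relaxation

The lower bound requires us to exclude other slow processes. The difficulty is that a window with atypical end values can itself be metastable. We begin with windows that have one end near a well or beyond it.

**Lemma 5.** *Given $N_0$ and $\varepsilon$, there is $\eta>0$ such that*
$$\operatorname{Var}_WF\le e^{\varepsilon/T}\langle|\nabla F|_W^2\rangle_W$$
*whenever $|W|\le N_0$ and one end is fixed at a value $b$ with $|b|\ge1-\eta$. The other end may have any value $a$, or be a wall.*

*Proof.* By symmetry and compactness, it suffices to obtain a constant $e^{o(1/T)}$ along sequences with $T\to0$, $|W|\to N\ge1$, $a\to a_*\in[-\infty,\infty]$ and $b\to b_*\in[1,\infty]$.

The limiting problem $\phi''=V'(\phi)$ has at most one solution. A nonconstant solution that reaches the level 1 has $e=\frac12\phi'^2-V>0$, so $\phi'$ never vanishes. If $a_*<1$, the equation $N=\int_{a_*}^{b_*}(2V+2e)^{-1/2}$ determines $e$. If $a_*\ge1$, or the end is a wall, then $\phi\ge1$ throughout, where $V$ is convex, and the maximum principle applies. It applies also at an infinite end, since there $\phi=\sqrt2/z+O(z)$.

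Divide $W$ into equal cells with length in $[\frac13,\frac12]$. A *sweep* resamples the unions of two adjacent cells from left to right. By Lemma 1, after one sweep the node values are bounded with probability tending to one. During any fixed number of further sweeps, they follow the deterministic iteration defined by $\phi_{\rm cl}$, up to $O(\sqrt T)$.

That iteration is monotone. Its orbits lie between a decreasing orbit started from a large constant and an increasing orbit started from the opposite constant. Given $\varepsilon'>0$, these two come within $\varepsilon'$ after a number of sweeps that is bounded far along the sequence. Otherwise we could pass to the limit along a subsequence, and then in the number of sweeps. The local solutions would agree on shared cells and give two different solutions of the limiting problem.

Thus, from any initial field, a bounded number of sweeps brings the nodes within $2\varepsilon'$ of one deterministic point with probability at least $\frac12$.

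Perform one more sweep. For bounded new node values, their density depends on the old values through kernels $K_t$ at bounded arguments, and through normalizing integrals. By Lemma 1, at least half of each integral comes from bounded arguments. Since $T\ln K_t$ has a continuous limit, the density varies with the old values by a factor at most $e^{\omega/T}$, where $\omega\to0$ with $\varepsilon'$. Given the new nodes, the cells are independent bridges.

So (6) applies with $\theta\ge ce^{-\omega/T}$. Lemma 1 bounds its right side and finishes the proof. ∎

For increasing observables we can remove both the bound on the length and the condition on the ends.

**Lemma 6.** *For each $\varepsilon>0$ there is $N_\varepsilon$ with the following property. Let $U$ be a window of length $N\in[N_\varepsilon,e^{E/2T}]$, and let $W\subset U$ avoid one of its outer thirds. For increasing $F$ and arbitrary end values,*

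$$\langle\operatorname{Var}_WF\rangle_U\le N^2e^{\varepsilon/T}\langle|\nabla F|_U^2\rangle_U. \tag{20}$$

*Proof.* We prove this for small $\varepsilon$, with $C\varepsilon$ in the exponent. Choose $t_\varepsilon$ from Lemma 2. Then choose $\eta$ small enough for (10) and for Lemma 5 with $N_0=4t_\varepsilon$. Call a value $b$ *good* if $|b|\ge1-\eta$.

*Step 1: a window with a good end.* We use a canonical path argument [18]. Let $W'=[0,N']$ have right end value $b\ge1-\eta$. Place nodes $z_i=it$, $0\le i\le r$, with $t\in[t_\varepsilon,2t_\varepsilon]$. Fix a threshold $y_0$: either $y_0=1-\eta$ with $N'$ bounded, or $y_0=0$ with $N'\le e^{E/2T}$.

Let $\phi$ have the conditional Gibbs law in $W'$. Independently, sample $\chi$ from $\mathbb P$ on $[0,z_{r-1}]$, conditioned to be at least $y_0$ at every node, and join it to $b$ by a bridge. By (8) and Lemma 3, the conditioning event has probability at least $\frac13$.

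Let $\phi^{(i)}$ equal $\phi$ on $[0,z_i]$ and $\chi$ on $[z_{i+1},N']$, with a Gibbs bridge in between. We may take $\phi^{(r-1)}=\phi$. If the left end is fixed, $\phi^{(0)}$ is independent of $\phi$. If it is a wall, one further resampling of $[0,z_1]$ achieves independence.

For $i\le r-2$, the density of $\phi^{(i)}$ relative to the law of $\phi$ is at most
$$\frac{3P_{N'-z_i}(x,b)}{P_t(x,y)\,P_t(y',b)}\le N'e^{C\varepsilon/T}.$$
Here $x,y,y'$ are the values at $z_i,z_{i+1},z_{r-1}$. We used (9), (10) and $y,y'\ge0$.

Consecutive fields $\phi^{(i)}$ and $\phi^{(i-1)}$ agree outside $W_i=[z_{i-1},z_{i+1}]\cap W'$. Compare the value of $F$ at each with $\langle F\rangle_{W_i}$, and sum over $i$ by the Cauchy–Schwarz inequality. This gives

$$\operatorname{Var}_{W'}F\le N'^2e^{C\varepsilon/T}\sum_i\big\langle\mathbf 1\{\phi(z_{i+1})\ge y_0\}\operatorname{Var}_{W_i}F\big\rangle_{W'}. \tag{21}$$

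Good ends of the other sign, or on the left, are treated by symmetry.

*Step 2: removing the condition on the end.* Suppose that $\operatorname{Var}_{W'}F\le\Lambda\langle|\nabla F|_{W'}^2\rangle_{W'}$ for all $W'\subset U$ with a good end and length at least $2N/3$. Let $U_1$ and $U_2$ be the left and right two-thirds of $U$.

Put $\varepsilon_1=d(1-\eta)/2$. Place $j$ test points in $U\setminus U_1$, spaced by $t_{\varepsilon_1}$ and at least that far from its ends. Let $\mathcal B$ be the event that no test value is good. Let $\mathcal G_\pm$ be the events that all are good with sign $\pm$. The values that are not good have $\varrho$-measure $e^{-(4\varepsilon_1+o(1))/T}$. Conditioning on the field one spacing beyond the first and last test points, (9) gives
$$\frac{\langle\mathbf 1_{\mathcal B}\rangle_U}{\langle\mathbf 1_{\mathcal G_\pm}\rangle_U}\le e^{[2E+2(j+1)\varepsilon_1-4j\varepsilon_1+o(1)]/T}\le e^{-4/T}$$
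for a large fixed $j$.

Let $F_0=F-\langle F\rangle_U$. The square of its positive part is increasing. By monotonicity, its mean given $\mathcal B$ is at most its mean given $\mathcal G_+$. The negative part is compared with $\mathcal G_-$ in the same way. Therefore
$$\langle\mathbf 1_{\mathcal B}\operatorname{Var}_{U_1}F\rangle_U\le\langle\mathbf 1_{\mathcal B}F_0^2\rangle_U\le e^{-4/T}\operatorname{Var}_UF.$$
When a test value is good, enlarge $U_1$ up to that point. This can only increase the mean conditional variance. Hence
$$\langle\operatorname{Var}_{U_1}F\rangle_U\le j\Lambda\langle|\nabla F|_U^2\rangle_U+e^{-4/T}\operatorname{Var}_UF,$$
and the same holds for $U_2$.

Resampling $U_2$ and then $U_1$ satisfies Doeblin's condition with $\theta=\inf P_{N/3}/\sup P_{N/3}$. By (12) and $E<1$, this is at least $e^{-1/T}$. So (6) gives
$$\operatorname{Var}_UF\le8e^{2/T}\langle\operatorname{Var}_{U_1}F+\operatorname{Var}_{U_2}F\rangle_U,$$
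and the error terms can be absorbed. Since $W$ lies in $U_1$ or $U_2$, we obtain
$$\langle\operatorname{Var}_WF\rangle_U\le4j\Lambda\langle|\nabla F|_U^2\rangle_U.$$

*Step 3: two applications.* First take $N=N_1$ large and fixed. Equation (21) with $y_0=1-\eta$ and Lemma 5 give $\Lambda=e^{C\varepsilon/T}$. Step 2 then proves (20) at length $N_1$.

Now let $N\ge2N_1$ and use (21) with $y_0=0$. Enclose each $W_i$ in a subwindow of $W'$ of length $N_1$, and apply the case just proved. These subwindows have bounded overlap, so $\Lambda=N^2e^{C\varepsilon/T}$. Step 2 completes the proof. ∎

## VI. Subexponential Lengths

Suppose that $L/\ln(1/T)\to\infty$ and $T\ln L\to0$, and let $F$ be increasing. We first show that $F$ is nearly constant in each phase.

Apply Lemma 6 with $U=[0,L]$. The function $G_1=\langle F\rangle_{U_1}$ depends on the right third of the interval, and $G_2=\langle F\rangle_{U_2}$ on the left third. Both differ from $F$ by at most $e^{o(1/T)}\mathcal D(F)$ in mean square.

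By (13), the joint density of the outer thirds relative to the product of their marginals is $(1+o(1))P_{L/3}(\phi(L/3),\phi(2L/3))$. By (11), it exceeds $\frac12$ when the two arguments have the same sign. Let $F_\pm$ be the mean of $G_2$ given $\pm\phi(L/3)>0$. Jensen's inequality gives
$$\langle(G_1-G_2)^2\rangle\ge\tfrac14\big\langle(G_1-F_\pm)^2\,\mathbf 1\{\pm\phi(2L/3)>0\}\big\rangle.$$
Hence

$$\big\langle(F-F_\pm)^2\,\mathbf 1\{\pm\phi(2L/3)>0\}\big\rangle\le e^{o(1/T)}\mathcal D(F). \tag{22}$$

We estimate $F_+-F_-$ by carrying a kink across $J=[0,L]$. Its density $q(x)=\langle\kappa_x\rangle$ obeys three bounds.

1. For $A\le x\le L-A$, one has $q(x)\ge c\Delta$. This follows from (7), (14), (17) and (b).
2. For $t_*\le x\le L-t_*$, one has $q(x)\ge(1-o(1))\Delta/4$. To see this, replace $g_0$ by $\min(g_0,1/T)$ in (7), and then replace $\kappa_x$ by $\kappa_x^\circ$ using (b). By (11) and (14), each wall contributes a factor $1+o(1)$.
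3. At the ends, $q(A)=q(L-A)\ge e^{c/T}\Delta$. Indeed, $m_A$ vanishes on $u(\cdot-A)$. Lemma 3, used with much finer accuracy, shows that almost all of $\mathbb E\kappa_A$ comes from fields with $\phi(0)$ close to $u(-A)$. Since $d(u(-A))>0$, we have $g_0\ge e^{c/T}$ there.

Under $\nu_A$ the field is positive at $2L/3$, and under $\nu_{L-A}$ it is negative. The third bound and (22) therefore give
$$(f(A)-F_+)^2+(f(L-A)-F_-)^2=o(1/\Delta)\,\mathcal D(F).$$
The first two bounds, (a) and Lemma 4 give
$$(f(A)-f(L-A))^2\le\int\frac{dx}q\int qf'^2\,dx\le\frac{4L}\Delta(E+O(\delta))\big\langle\mathbf 1\{\phi(0)<0<\phi(L)\}\,|\nabla F|_J^2\big\rangle.$$

An antikink gives the corresponding estimate with the disjoint event $\phi(0)>0>\phi(L)$. Averaging the two, we find $(F_+-F_-)^2\le(2L/\Delta)(E+O(\delta))\mathcal D(F)$. By (22),
$$\operatorname{Var}F\le\frac L{2\Delta}(E+O(\delta))\,\mathcal D(F).$$
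In this regime $\Delta^2+k^2\sim2\Delta/L$, so this is the lower bound in (4).

## VII. Crossover to the Infinite Domain

Now let $L\ge e^{c/T}$, again with $F$ increasing. Fix $\beta>0$ small compared with $c$ and with the exponents in (15) and Sec. IV A. Put $\ell=\lceil e^{2\beta/T}\rceil$. Choose $M=(1+o(1))e^{\beta/T}$ so that $n=L/M$ is an integer congruent to 1 modulo $\ell$. Every factor $e^{o(1/T)}$ is now $M^{o(1)}$.

Let $z_j=(j-\frac12)M$. For $1\le j\le n$ put
$$W_j=[z_{j-1}-R,\,z_{j+1}+R]\cap[0,L],\qquad v_j=\langle\operatorname{Var}_{W_j}F\rangle.$$
Lemma 6 with $N=7M$ gives

$$\sum_jv_j\le M^{2+o(1)}\,\mathcal D(F). \tag{23}$$

Until Sec. VII D we assume $L\le4e^{3/T}$.

### A. An embedded Ising chain

Call $[z_j-R,z_j+R]$ the $j$th *link*, and put $\alpha=e^{-\Delta R}$. Given the field, attach independent spins $\sigma_j=\pm1$ to the links. If a link has end values $a,b$, its spin has the law
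$$\frac{(1+\alpha\sigma_js(a))(1+\alpha\sigma_js(b))}{2(1+\alpha^2s(a)s(b))}.$$
This is positive by (15). The construction is in the spirit of Nummelin splitting [19].

By (11) and (12), $P_{2R}(a,b)$ equals $1+\alpha^2s(a)s(b)$ up to a relative error $e^{-3R/2}$. Make this replacement on every link, and divide out the two wall factors (13). The resulting measure $\tilde\mu$ has density $1+O(e^{-R})$ relative to the true joint law of field and spins.

Under $\tilde\mu$ the link weights factorize. The spins form exactly an Ising chain with free ends and neighbor correlation $e^{-\vartheta}$, where $\vartheta=\Delta M$. Given the spins, the pieces of field between links are independent, and the links are bridges joining them.

Let $\Phi(\sigma)=\tilde\mu[F|\sigma]$, and let $\Pi_j$ subtract the conditional mean over $\sigma_j$. Then

$$\tilde\mu[(\Pi_j\Phi)^2]\le2v_j,\qquad\tilde\mu[(F-\Phi)^2]\le C\sum_jv_j. \tag{24}$$

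The first bound holds because $\tilde\mu[\langle F\rangle_{W_j}|\sigma]$ does not depend on $\sigma_j$. The second is the Efron–Stein inequality for the independent pieces and the independent noises generating the bridges. Resampling any one of these changes the field only inside some $W_j$.

### B. Only kink displacements contribute

Set $a_j=1$ if $\sigma_{j-1}\ne\sigma_{j+1}$, so that flipping $\sigma_j$ displaces a kink. Set $a_j=1/M$ otherwise, and also at a free end.

**Lemma 7.** *For every function $\Phi$ of the spins,*

$$\operatorname{Var}\Phi\le\frac{2+o(1)}{M^2(\Delta^2+k^2)}\sum_j\tilde\mu[a_j(\Pi_j\Phi)^2]+C\ell^2\sum_j\tilde\mu[(\Pi_j\Phi)^2]. \tag{25}$$

*The same holds with $k=0$ for a chain whose number of sites is 1 modulo $\ell$ and which has one or both end spins fixed.*

*Proof.* Put $Y_j=\Pi_j\sigma_j$. In the interior $Y_j=\sigma_j-(\sigma_{j-1}+\sigma_{j+1})/(2\cosh\vartheta)$, and at a free end $Y_1=\sigma_1-e^{-\vartheta}\sigma_2$. Let $\mathcal A$ be the matrix of these linear expressions in the unfixed spins.

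Under monotone coupling of the heat-bath dynamics, differences of mean magnetizations evolve by $e^{-t\mathcal A}$ [11]. So if $w>0$ and $\mathcal Aw\ge\lambda w$, then $\lambda\operatorname{Var}\Phi\le\sum_j\tilde\mu[(\Pi_j\Phi)^2]$.

Call every $\ell$th spin *coarse*, starting from an end, and let $\bar\Phi$ be the mean of $\Phi$ given the coarse spins. Between coarse spins take $w_i=\sin(\pi i/\ell)$. This bounds $\tilde\mu[(\Phi-\bar\Phi)^2]$ by the last term of (25).

The coarse spins form an Ising chain with parameter $\ell\vartheta$. For free ends take $w=\cos k'(z-L/2)$, where $k'$ is the smallest positive root of
$$\tan\big(k'(L-M)/2\big)\tan(k'\ell M)=\tanh\ell\vartheta.$$
Then $k'/k\to1$, and
$$\lambda=1-\frac{\cos k'\ell M}{\cosh\ell\vartheta}=(1+o(1))\tfrac12\ell^2M^2(\Delta^2+k^2).$$
With a fixed end, $w=1$ gives this bound with $k=0$. It remains to estimate the variance of $\bar\Phi$ under resampling of one coarse spin.

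Label that spin 0, and let $[\cdot]$ denote averaging given the other coarse spins. The variance is $[\Phi Y]^2/[Y^2]$, where $Y=\sigma_0-[\sigma_0]$. For an interior spin, comparison of coefficients gives
$$Y=\sum_{|i|<\ell}b_iY_i,\qquad b_i=\frac{\sinh(\ell-|i|)\vartheta}{\cosh\ell\vartheta\,\tanh\vartheta}=(1+o(1))(\ell-|i|).$$
Therefore

$$[\Phi Y]^2\le\sum_ib_i[a_i(\Pi_i\Phi)^2]\ \sum_ib_i[Y_i^2/a_i]. \tag{26}$$

Since $[Y_i\sigma_l]=\delta_{il}[Y_i^2]$,
$$\sum_ib_i[Y_i^2]=\sum_{|l|<\ell}[Y\sigma_l]=[Y^2]\sum_{|l|<\ell}\frac{\sinh(\ell-|l|)\vartheta}{\sinh\ell\vartheta}=(1+o(1))\,\ell\,[Y^2].$$
Given equal neighbors, $Y_i$ has variance at most $\vartheta^2$. The factors $1/a_i$ thus add at most $CM\ell^2\vartheta^2$ to the last sum in (26). This is $o(\ell[Y^2])$, because $[Y^2]\ge\tanh^2\ell\vartheta$ and $\ell\gg M$.

At a free end, put $\hat b_i=2e^{-\ell\vartheta}\sinh((\ell-i)\vartheta)/\tanh\vartheta$. The coefficients are $b_i=\hat b_i\sim2(\ell-i)$ for $i\ge1$, and $b_0=\hat b_0/(1+e^{-2\vartheta})\sim\ell$. The same identity gives $\sum b_i[Y_i^2]\sim\frac\ell2[Y^2]$. The factors $1/a_i$ add at most $CM\ell\vartheta$, which is again negligible because $[Y^2]\ge\ell\vartheta$.

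In both cases the variance is at most $(1+o(1))\,\ell\sum_i(\ell-|i|)[a_i(\Pi_i\Phi)^2]$. Summed over coarse spins, these weights give $(1+o(1))\ell^2$ at each site. Division by $\lambda$ proves (25). ∎

### C. A single displacement

We now estimate $H_j=\tilde\mu[\mathbf 1\{\sigma_{j-1}\ne\sigma_{j+1}\}(\Pi_j\Phi)^2]$. Put $z_j=0$, $J=[-M+R,M-R]$ and $M'=M-2R$. By symmetry take $\sigma_{j-1}=-1$ and $\sigma_{j+1}=1$.

Under $\mathbb P$, this event has probability $(1+o(1))\Delta M/2$. Let $\mathbb Q$ be the conditional law of $(\phi|_J,\sigma_j)$ given it. Up to a factor $1+O(e^{-R})$, $\mathbb Q$ is also the law under $\tilde\mu$ given all spins other than $\sigma_j$.

Let $\mathcal K$ be the event that $\phi$ is within $\delta^2$ of some $u(\cdot-x_0)$ on $J$, with $x_0$ at least $3R$ from $0$ and $\pm M$, and $\sigma_j=-\operatorname{sgn}x_0$. If $\mathcal K$ fails, one of three things occurs:

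* the event $\mathcal X_J$;
* a zero of $\phi$ within $3R$ of $0$ or $\pm M$;
* one of the three spins opposes the common sign of both ends of its link.

The last has $\mathbb P$-probability $O((\Delta R)^2)$, by (11) and (15). With Lemma 3 this gives
$$\mathbb Q(\mathcal K^c)\le M^{-1+o(1)},\qquad\mathbb Q(\mathcal X_J)\le M^{-3}.$$

Call the end values $(a,b)$ of $J$ *regular* if, given them, $\mathcal K^c$ has probability at most $M^{-1/2}$ and $\mathcal X_J$ at most $M^{-2}$. These conditional probabilities are the same under $\mathbb Q$ and $\mu$. By Markov's inequality, irregular values have $\mathbb Q$-probability at most $M^{-1/2+o(1)}$. Regular values satisfy $a\le-\frac12$ and $b\ge\frac12$.

For regular values and $|x|\le M'$,
$$\langle\kappa_x^\circ\rangle_J=\frac{\mathbb E\big[P_t(a,\phi(x-A))\,\kappa_x^\circ\,P_{t'}(\phi(x+A),b)\big]}{P_{|J|}(a,b)},\qquad R-A\le t,t'\le2M.$$
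By (11) and (15), both kernels in the numerator equal $2+O(e^{-c/T})$. So this quantity is independent of $x$ to that relative accuracy. By (b), it differs from $q(x)$ by $O(M^{-3/2})$. By (a), $\int_{-M'}^{M'}q=1+O(M^{-1/2})$. Thus
$$q(x)=\frac{1+O(M^{-1/2})}{2M}.$$

Define
$$\hat\sigma=-\frac1{2M}\int_{-M'}^{M'}\operatorname{sgn}(x)\,\frac{\kappa_x}{q(x)}\,dx$$
for regular end values, and $\hat\sigma=0$ otherwise. Then $|\hat\sigma|\le2$ and $\langle\hat\sigma\rangle_J=0$. For regular values, $\hat\sigma=\sigma_j+O(M^{-1/2})$ on $\mathcal K$. Hence

$$\mathbb Q[(\hat\sigma-\sigma_j)^2]\le M^{-1/2+o(1)}. \tag{27}$$

For regular values, integration by parts gives $\langle F\hat\sigma\rangle_J=-\frac1{2M}\int(M'-|x|)f'(x)\,dx$. The Cauchy–Schwarz inequality, Lemma 4 and (a) then give

$$\langle F\hat\sigma\rangle_J^2\le\frac14\int_{-M'}^{M'}(M-|x|)f'^2\,dx\le\frac{M^2}2\Big\langle\int_J\Big[E\Big(1-\frac{|z|}M\Big)+O(\delta)\Big](\nabla F)^2dz\Big\rangle_J. \tag{28}$$

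Given unequal neighbors, $\sigma_j$ is unbiased under $\tilde\mu$ and independent of the field outside $W_j$. Therefore
$$|\Pi_j\Phi|=\Big|\tilde\mu\big[(F-\langle F\rangle_{W_j})\,\sigma_j\,\big|\,\sigma_i,\ i\ne j\big]\Big|.$$
Replace $\sigma_j$ by $\hat\sigma$, bounding the error by (27) and the Cauchy–Schwarz inequality. Then average over $J$ first. Using the true conditional law there introduces an error of order $e^{-R}v_j^{1/2}$ in $L^2$. By (28),

$$H_j\le\frac{M^2}2\Big\langle\int_{|z-z_j|\le M}\Big[E\Big(1-\frac{|z-z_j|}M\Big)+O(\delta)\Big](\nabla F)^2dz\Big\rangle+M^{-1/3}v_j. \tag{29}$$

The triangular weights in (29) sum to at most one. Combining (23), (24), (25) and (29), we obtain

$$\operatorname{Var}F\le\Big[\frac{E+O(\delta)}{\Delta^2+k^2}+M^7\Big]\mathcal D(F). \tag{30}$$

Since $k\le\pi/L$ and $\beta$ is small, the term $M^7$ is negligible. This proves the lower bound for $L\le4e^{3/T}$.

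### D. The infinite-domain limit

For $L>4e^{3/T}$ we have $k=o(\Delta)$. Cover the interval by blocks with lengths of order $e^{3/T}$, consecutive blocks overlapping by about $e^{2/T}$. A block runs between two coarse sites $p<p'$, or between a coarse site and a wall. It consists of the spins strictly between these sites and the field on $(z_p-R,z_{p'}+R)$.

Let $\mathsf E_i$ be the conditional expectation, under the true joint law, that resamples block $i$. Put $\mathsf Q_i=1-\mathsf E_i$. Projections for nonconsecutive blocks commute.

Given the exterior of two consecutive blocks, the two sides of their overlap interact only through a kernel $P_t$ with $\Delta t\to\infty$. By (11), this kernel is $1+o(1)$ uniformly. So $\mathsf E_i\mathsf E_{i+1}$ is within $\epsilon=o(1)$, in norm, of the expectation over the union. The two-projection inequality [20] then gives
$$\mathsf Q_i\mathsf Q_{i+1}+\mathsf Q_{i+1}\mathsf Q_i\ge-\epsilon\,(\mathsf Q_i+\mathsf Q_{i+1}).$$
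Hence $(\sum\mathsf Q_i)^2\ge(1-2\epsilon)\sum\mathsf Q_i$. Only constants are annihilated by every $\mathsf Q_i$, so
$$\operatorname{Var}F\le(1+o(1))\sum_i\langle(\mathsf Q_iF)^2\rangle.$$

Apply Secs. VII A–C inside each block, using Lemma 7 with fixed end spins, and average over the exterior. This produces the same nonnegative local terms as before, with $k=0$. The terms in overlaps are counted twice. Following [21], we average over shifts of the overlaps through a distance $e^{3/T}$. Each term is then counted $1+o(1)$ times, and (30) follows with $k=0$.

This bound is uniform in $L$. Letting $L\to\infty$ at fixed $T$ and using (13) gives it for local observables on $\mathbb R$. Sending $\delta\to0$ completes the proof of the theorem. ∎

## VIII. Discussion

### A. Is there a second change in activation behavior?

There is, at a length far beyond the critical length $\pi$ of Refs. [1,2]. For $L=e^{\lambda/T}$ with $\lambda>0$, Eq. (4) gives
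$$-T\ln\gamma\to E+\min(\lambda,E).$$
For $\lambda<E$, the rate is set by a kink that enters at a wall and crosses the sample. For $\lambda>E$, the walls are irrelevant and the activation energy is that of a kink pair. The corner at $\lambda=E$ is rounded on the scale $L\sim1/\Delta$, and the equation $k\tan(kL/2)=\Delta$ gives the full crossover function.

The infinite-domain expression of Ref. [2], proportional to $T^{-1/2}e^{-E/T}$ per unit length, has the temperature dependence of the kink density (17). The relaxation rate on the infinite line is exponentially smaller, and its prefactor does not depend on $T$.

### B. How is the result related to quantum tunneling?

The correspondence of Ref. [2] identifies the noise strength with $\hbar$ and matches the saddle configurations of the two problems. Equation (4) extends it to a relation between their spectra. On the infinite line,
$$\gamma\sim\frac{(\text{tunnel splitting})^2}{E\,\hbar},\qquad\hbar=T,$$
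with the prefactor included.

### C. What remains open?

The theorem concerns the spectral gap rather than first-passage times, and it gives no rate for the error $o(1)$. It also does not cover lengths that diverge but remain $O(\ln(1/T))$. There the attraction between the kink and the walls acts over a non-negligible fraction of the interval. That range should connect (4) to the fixed-length laws of Refs. [3–5].
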